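# On unconditional sequences in Banach spaces having unconditional analytic martingales

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every infinite dimensional Banach space with the analytic UMD property contains an unconditional basic sequence, and even a subsymmetric one. In fact $X$ has the analytic UMD property exactly when, from any sequence of infinite dimensional subspaces of $L_1(X)$, one can pick an unconditional basic sequence with one term in each subspace. We also show that for $1<p<\infty$ Odell's theorem on unconditional subsequences holds in all quotients of $L_p(X)$ exactly when $X$ is UMD, and we answer Odell's question on the uniformity of the constant in the negative.

## §0. Introduction

A Banach space has *property (WU)* if each normalized weakly null sequence in it admits an unconditional subsequence. Maurey and Rosenthal [MR] showed that this can fail. Odell [O] established (WU) for all quotients of spaces with a shrinking unconditional f.d.d., and Johnson and Zheng [JZ] later embedded these quotients into spaces with shrinking unconditional bases.

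Behind this work lies the question of which spaces contain an unconditional basic sequence at all. Some do not [GM], and uniform convexity does not help [F]. Every infinite dimensional subspace of $L_1$ does [R], although Johnson, Maurey and Schechtman [JMS] showed that $L_1$ fails (WU). We give a positive answer under a local condition which $L_1$ satisfies and which involves no lattice or basis.

Let $\mathbb T$ be the set of scalars of modulus one, so $\mathbb T=\{\pm1\}$ in the real case. Let $z_1,z_2,\dots$ be independent and uniform on $\mathbb T$. A *$\mathbb T$-martingale* in $X$ is a finite sum $\sum z_kv_k$, where $v_k=v_k(z_1,\dots,z_{k-1})$ is a Borel function taking finitely many values in $X$. For $1\le p<\infty$ let $\beta_p(X)$ be the least $\beta\le\infty$ such that
$$\Big\|\sum\varepsilon_kz_kv_k\Big\|_p\le\beta\Big\|\sum z_kv_k\Big\|_p$$
for all such sums and all $\varepsilon_k=\pm1$.

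For real $X$ and $p>1$ this is the UMD constant (see [HNVW]). A complex space has the *analytic UMD property* (AUMD) if $\beta_p(X)<\infty$. This does not depend on $p\in[1,\infty)$, and it holds for $L_1$ and for all complex UMD spaces [G]. We write $L_p(X)=L_p([0,1];X)$. By Fubini's theorem, $\beta_p(L_p(X))=\beta_p(X)$.

A *transversal* of a sequence of subspaces $(F_i)$ is a sequence of nonzero vectors $y_i\in F_i$. Our main result is the following.

**Theorem A.** *Let $X$ be a complex Banach space and let $1\le p<2$. Then $X$ is AUMD if and only if every sequence of infinite dimensional subspaces of $L_p(X)$ has a transversal which is an unconditional basic sequence. In particular, every infinite dimensional AUMD space contains an unconditional basic sequence.*

No relation between the subspaces is assumed. The proof shows that the infimum of the unconditional constants which can be guaranteed is exactly $\beta_p(X)$. The sequence obtained can be improved further.

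**Theorem B.** *Every normalized unconditional basic sequence in an AUMD space has a subsymmetric subsequence.*

Thus no hereditarily indecomposable space is AUMD. Since $c_0$ is not AUMD, James' theorem [LT] shows that every infinite dimensional AUMD space contains $\ell_1$ or an infinite dimensional reflexive subspace. It also contains a minimal subspace, because every space saturated with subsymmetric sequences does [Pe].

If one asks for subsequences instead of transversals, the dividing line is UMD. Aldous [A] proved that $X$ is UMD if $L_p(X)$ has an unconditional basis. We reach the same conclusion from the conclusion of Odell's theorem.

**Theorem C.** *Let $X$ be a real Banach space and let $1<p<\infty$. Every quotient of $L_p(X)$ has (WU) if and only if $X$ is UMD. If $p<2$, this is also equivalent to (WU) for $L_p(X)$ itself.*

The substance here is the necessity of UMD.

A space has *uniform-(WU)* if the unconditional subsequences can be found with a single constant. Problem 3 of [O] asks whether (WU) implies uniform-(WU).

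**Theorem D.** *There is a reflexive space which fails uniform-(WU) and in which every normalized weakly null sequence has a subsequence equivalent to the unit vector basis of $\ell_2$.*

Several of our tools are borrowed. The function in Lemma 1.1 is Burkholder's [B], and a subharmonic version for AUMD spaces is due to Piasecki [Pi]. Stabilizing Lipschitz functions on large subspaces goes back to Milman [MS], and was used for sequences of subspaces in [ORS]. The coding of finite sequences by cardinalities is that of [MR]. The idea of using it to reproduce martingales inside every subsequence comes from [JMS].

All spaces are nonzero. For nonzero vectors $y_i$, let ${\rm unc}(y_i)$ be the least $K\le\infty$ such that $\|\sum\varepsilon_ia_iy_i\|\le K\|\sum a_iy_i\|$ for all finitely nonzero scalars $(a_i)$ and all $\varepsilon_i=\pm1$. It is finite exactly when $(y_i)$ is an unconditional basic sequence. Theorems A–D are proved in §§1–4, and §5 lists some questions.

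## §1. The proof of Theorem A

In this section the scalars may be real or complex. We begin with Burkholder's function. A little room in the constant makes it locally Lipschitz, which will allow us to use concentration of measure.

**Lemma 1.1.** *Let $\beta=\beta_p(X)<K<\infty$. There is a function $U:X\times X\to\mathbb R$ such that:*

a) *$U(0,0)=0$ and $U(x,y)\ge\|x-y\|^p-K^p\|x+y\|^p$;*

b) *$U$ is Lipschitz on $\{\|x\|,\|y\|\le R\}$, with a constant depending only on $p,\beta,K,R$;*

c) *$\int_{\mathbb T}U(x+zw,y)\,dz\le U(x,y)$ and $\int_{\mathbb T}U(x,y+zw)\,dz\le U(x,y)$ for all $x,y,w\in X$.*

*Proof.* Put $G(x,y)=\|x-y\|^p-K^p\|x+y\|^p$. For a $\mathbb T$-martingale, let $f$ be the sum of its odd numbered terms and $g$ the sum of its even numbered terms. Define
$$U(x,y)=\sup\mathbb E\,G(x+f,y+g),$$
the supremum being over all $\mathbb T$-martingales. The zero martingale and the inequality $\|f-g\|_p\le\beta\|f+g\|_p$ give a).

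Let $\|x\|,\|y\|\le R$ and $t=\|f+g\|_p$. Then
$$\mathbb E\,G(x+f,y+g)\le(2R+\beta t)^p-K^p(t-2R)_+^p .$$
This tends to $-\infty$ as $t\to\infty$, whereas $G(x,y)\ge-(2KR)^p$. So the supremum may be restricted to $t\le t_0(p,\beta,K,R)$. The corresponding functions $(x,y)\mapsto\mathbb E\,G(x+f,y+g)$ are uniformly bounded and uniformly Lipschitz on our set. This gives b).

For c), take $R\ge\|x\|+\|y\|+\|w\|$ and $\delta>0$. Partition $\mathbb T$ into finitely many Borel sets $A_j$ of diameter at most $\delta$, and pick $\zeta_j\in A_j$. For each $j$ choose a martingale with $t\le t_0$ which attains $U(x+\zeta_jw,y)$ to within $\delta$.

Consider the martingale with $v_1=w$ and $v_2=0$ which, on $\{z_1\in A_j\}$, continues as the $j$-th martingale in the variables $z_3,z_4,\dots$. By the uniform Lipschitz bound it shows that
$$U(x,y)\ge\int_{\mathbb T}U(x+zw,y)\,dz-O(\delta).$$
For the second inequality take $v_1=0$ and $v_2=w$, and branch according to $z_2$. ∎

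**Lemma 1.2.** *Let $K$ and $U$ be as above, let $0<\delta<1$, and let $1/2\le\|y_n\|\le1$ for all $n$. Let $C_n$ be the set of pairs $(\sum_{i\in A}a_iy_i,\sum_{i\in B}a_iy_i)$, where $A,B$ partition $\{1,\dots,n-1\}$ and $|a_i|\le1$. Suppose that for all $n$, all $(x,y)\in C_n$ and all $|a|\le1$,*
$$\max\{U(x+ay_n,y),\,U(x,y+ay_n)\}\le U(x,y)+2^{-n}\delta^p.\tag{1.1}$$
*Then ${\rm unc}(y_n)\le(K+\delta)/(1-\delta)$.*

*Proof.* Let $w=\sum a_iy_i$ be a finite sum with $\max|a_i|=|a_j|=1$, and fix signs $\varepsilon_i$. Starting from $(0,0)$, add $a_iy_i$ to the first variable of $U$ if $\varepsilon_i=1$, and to the second otherwise. By (1.1) the final value of $U$ is at most $\delta^p$. So Lemma 1.1 a) gives
$$\Big\|\sum\varepsilon_ia_iy_i\Big\|\le K\|w\|+\delta .$$
Changing only the $j$-th sign, we get $1\le2\|y_j\|\le(1+K)\|w\|+\delta$. Hence $\delta\le\delta(1+K)\|w\|/(1-\delta)$, and the lemma follows. ∎

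Lemma 1.1 c) gives (1.1) only on average over the argument of $a$. The key step is that, for a random vector in a large subspace, the average controls every value of $a$.

**Proposition 1.3.** *Let $1\le p<\infty$ and $\beta_p(X)<K'<\infty$. There are integers $k_n$, depending only on $p$, $\beta_p(X)$ and $K'$, such that every sequence of subspaces $F_n\subseteq X$ with $\dim F_n\ge k_n$ has a transversal with ${\rm unc}(y_n)\le K'$.*

*Proof.* Choose $K>\beta_p(X)$ and $0<\delta<1$ with $(K+\delta)/(1-\delta)\le K'$. Suppose that $y_1,\dots,y_{n-1}$ have been chosen as in Lemma 1.2.

By Dvoretzky's theorem, real or complex, $F_n$ has an $N$-dimensional subspace with a Hilbertian norm $|\cdot|$ satisfying $|w|/2\le\|w\|\le|w|$. Here $N\to\infty$ as $k_n\to\infty$. Let $w$ be uniformly distributed on the sphere $\{|w|=1\}$.

Fix $(x,y)\in C_n$ and $|a|\le1$, and let $h(w)$ be $U(x+aw,y)$ or $U(x,y+aw)$. The law of $w$ is invariant under multiplication by $\mathbb T$, so $\mathbb Eh\le U(x,y)$ by Lemma 1.1 c). Also $h$ is $L$-Lipschitz, where $L$ comes from Lemma 1.1 b) with $R=n$. Lévy's inequality [MS] gives absolute constants $c,C>0$ with
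$$\mathbb P\big(h>U(x,y)+t\big)\le C\exp(-cNt^2/L^2).\tag{1.2}$$

Take $t=2^{-n-1}\delta^p$. By the Lipschitz property, (1.1) holds for $y_n=w$ as soon as $h(w)\le U(x,y)+t$ for all $(x,y,a)$ in a sufficiently fine net. We obtain this net by listing the partitions $A,B$ and discretizing $a_1,\dots,a_{n-1},a$. Its cardinality therefore depends only on $n$, $L$ and $t$.

For $k_n$ large, (1.2) and a union bound provide a suitable $w$. This completes the induction, and Lemma 1.2 applies. ∎

We turn to the converse. The first step is to replace the $z_k$ by infinitely divisible variables. Let $\gamma$ be a standard Gaussian with $\mathbb E|\gamma|^2=1$, rotation invariant in the complex case. Let $\Pi$ be an independent Poisson variable of mean 1, and let $S_1,S_2,\dots$ be independent copies of $S=\sqrt\Pi\,\gamma$. An *$S$-martingale* is a finite sum $\sum S_k\varphi_k$, where $\varphi_k=\varphi_k(S_1,\dots,S_{k-1})$ is a Borel function with finitely many values.

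**Lemma 1.4.** *Let $0<K<\beta_p(X)$. There are an $S$-martingale in $X$ and signs $\varepsilon_k$ with*
$$\Big\|\sum S_k\varphi_k\Big\|_p<1\quad\text{and}\quad\Big\|\sum\varepsilon_kS_k\varphi_k\Big\|_p>K.\tag{1.3}$$
*If the scalars are real and $p>1$, we may also arrange that there is an $S$-martingale in $X^*$, of the same length, with*
$$\Big\|\sum S_k\psi_k\Big\|_{p'}<1\quad\text{and}\quad\sum\varepsilon_k\,\mathbb E\langle\varphi_k,\psi_k\rangle>K.\tag{1.4}$$

*Proof.* Let $q>2$, $\tau>0$ and $N\in\mathbb N$. Let $\nu$ be the first $k\le N$ with $\tau|S_1+\dots+S_k|\ge1$, and put $\nu=N$ if there is none. Set $T=\tau(S_1+\dots+S_\nu)$ and $D=\tau S_\nu$. Then $|T|\le1+|D|$, and $|T|\ge1$ on $\{\nu<N\}$. By Wald's identities,
$$\tau^2\,\mathbb E\nu=\mathbb E|T|^2\le2+2\|D\|_q^2$$
and
$$\|D\|_q^q\le\tau^q\,\mathbb E|S|^q\,\mathbb E\nu\le\tau^{q-2}\,\mathbb E|S|^q\,(2+2\|D\|_q^2).$$
So $\|D\|_q\to0$ as $\tau\to0$, uniformly in $N$. Moreover $\mathbb P(\nu=N)\le\mathbb E\nu/N$. Choosing $\tau$ small and then $N$ large makes both $\||T|-1\|_q$ and $\mathbb P(T=0)$ arbitrarily small. The law of $T$ is invariant under $\mathbb T$.

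Take a $\mathbb T$-martingale $f=\sum_{j\le m}z_jv_j$ and signs $\varepsilon_j$ with $\|f\|_p<1$ and $\|\sum\varepsilon_jz_jv_j\|_p>K$. Form independent copies $T_1,\dots,T_m$ of $T$ from consecutive groups of $N$ of the variables $S_k$. Put $z_j'=T_j/|T_j|$, with $z'_j=1$ if $T_j=0$. We may realize the $z_j$ so that $z_j=z_j'$ whenever $T_j\ne0$.

Now $\sum_jT_jv_j(z_1',\dots,z'_{j-1})$ is an $S$-martingale. The $v_j$ are bounded, so its $j$-th summand is as close to $z_jv_j$ in $L_q(X)$ as we wish. Take $q\ge p$ and give the sign $\varepsilon_j$ to the whole $j$-th group. This proves (1.3).

For (1.4), choose $g:\{\pm1\}^m\to X^*$ with $\|g\|_{p'}<1$ and $\mathbb E\langle\sum\varepsilon_jz_jv_j,g\rangle>K$. Multiply $f$ and $g$ by a new independent sign $z_0$, placed first. Then $z_0g$ has mean zero, and every mean zero function on a discrete cube is a $\mathbb T$-martingale. Make the same substitution in both $z_0f$ and $z_0g$, with $q\ge\max(p,p')$. It remains to note that
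$$\mathbb E\Big\langle\sum\varepsilon_kS_k\varphi_k,\sum S_k\psi_k\Big\rangle=\sum\varepsilon_k\,\mathbb E\langle\varphi_k,\psi_k\rangle .\qquad∎$$

We next describe the coding, which is used again in §3. Fix positive numbers $K_m$ increasing strictly to $\beta_p(X)$. Let $\varphi^m_k,\varepsilon^m_k$ $(k\le\ell_m)$, and $\psi^m_k$ when available, be given by Lemma 1.4 for $K_m$. Let $H=\ell_2$, and let $\mathcal D$ be a countable dense subset of its unit sphere.

A *block* is a family $b=(h_i)_{i\in I}$ in $\mathcal D$, with $I\subseteq\mathbb N$ finite and nonempty. A *node* is a tuple $s=(m;b_1,\dots,b_{k-1})$ with $1\le k\le\ell_m$. Its *predecessors* are the nodes $s_j=(m;b_1,\dots,b_{j-1})$, $j<k$. For this node put $\delta_s=2^{-m}/\ell_m$, and let $B_s\ge1$ bound the norms of the values of $\varphi_k^m$ and $\psi_k^m$.

There are countably many nodes, and we identify them with the positive integers. We add an index $0$, with $B_0=1$ and $\delta_0=\|S\|_p/2$.

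Suppose that integers $1=n_0<n_1<\cdots$ are given. For $s\ge0$ and $i\in\mathbb N$, take a Poisson variable $\Pi_i^s$ of mean $1/n_s$ and a standard Gaussian process $\gamma_i^s$ on $H$, all independent. Thus $\gamma^s_i(h)$ is linear in $h$ and has the law of $\|h\|\gamma$. Put
$$\theta_i^s(h)=\sqrt{\Pi_i^s}\,\gamma_i^s(h),\qquad S(s,b)=\sum_{i\in I}\theta_i^s(h_i).$$

Condition on the Poisson variables. For any unit vectors $h_i$, we see that $S(s,b)$ has the law of $\sqrt{\Pi'}\,\gamma$, where $\Pi'$ is Poisson of mean $|I|/n_s$. In particular it has the law of $S$ if $|I|=n_s$. For $p\le2$ we have $\mathbb E(\Pi')^{p/2}\le\min\{\mathbb E\Pi',(\mathbb E\Pi')^{p/2}\}$, and therefore
$$\|S(s,b)\|_p\le\min\{(|I|/n_s)^{1/p},\,(|I|/n_s)^{1/2}\}.\tag{1.5}$$

Let $\Phi_0=x_0$ be a unit vector of $X$. For $s=(m;b_1,\dots,b_{k-1})$ let
$$\Phi_s=\varphi^m_k\big(S(s_1,b_1),\dots,S(s_{k-1},b_{k-1})\big).$$

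Call $(b_1,\dots,b_{\ell_m})$ *$m$-special* if the index sets satisfy $I_1<I_2<\cdots$ and $|I_k|=n_{s_k}$, where $s_k=(m;b_1,\dots,b_{k-1})$. In that case the variables $S(s_k,b_k)$ are independent copies of $S$. Hence $\sum_k\Phi_{s_k}S(s_k,b_k)$ is a copy of the $m$-th $S$-martingale.

**Proposition 1.5.** *Let $1\le p<2$. There are isomorphic embeddings $J_i:H\to L_p(X)$ with the following property. For any unit vectors $h_i\in H$, the sequence $(J_ih_i)$ is seminormalized and weakly null, and ${\rm unc}(J_ih_i)_{i\in M}\ge\beta_p(X)$ for every infinite $M\subseteq\mathbb N$.*

*Proof.* Define $r$ and $\kappa>0$ by $\kappa=1/p-1/r=1/r-1/2$. Choose the $n_t$ inductively so that
$$B_t(n_s/n_t)^\kappa\le2^{-t-1}\delta_s\quad(s<t),\qquad\sum_{s<t}B_s(n_s/n_t)^\kappa\le\delta_t/2 .$$
Put
$$J_ih=\sum_{t\ge0}n_t^{1/r}\,\Phi_t\,\theta_i^t(h).$$

Let $b=(h_i)_{i\in I}$ consist of unit vectors, with $|I|=n_s$. By (1.5),
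$$\Big\|n_s^{-1/r}\sum_{i\in I}J_ih_i-\Phi_sS(s,b)\Big\|_p\le\sum_{t<s}B_t\Big(\frac{n_t}{n_s}\Big)^\kappa+\sum_{t>s}B_t\Big(\frac{n_s}{n_t}\Big)^\kappa\le\delta_s.\tag{1.6}$$
For $s=0$ this shows that the series defining $J_ih$ converges uniformly in $i$ and in $\|h\|=1$. It also gives $\delta_0\|h\|\le\|J_ih\|\le3\delta_0\|h\|$.

For fixed $t$, the sequence $(\theta_i^t(h_i))_i$ is bounded and orthogonal in $L_2$. Multiplication by $\Phi_t$ is bounded from $L_2$ to $L_p(X)$. It follows that $(J_ih_i)$ is weakly null.

Fix $M$ and $m$. We choose an $m$-special sequence $b_k=(h_i')_{i\in I_k}$ one block at a time. Once $s_k$ is known, take $I_k\subseteq M$ beyond $I_{k-1}$, of cardinality $n_{s_k}$. Then take $h_i'\in\mathcal D$ so close to $h_i$ that, by (1.6),
$$w_k=n_{s_k}^{-1/r}\sum_{i\in I_k}J_ih_i$$
lies within $2\delta_{s_k}$ of $\Phi_{s_k}S(s_k,b_k)$. By (1.3),
$$\Big\|\sum w_k\Big\|\le1+2^{1-m},\qquad\Big\|\sum\varepsilon^m_kw_k\Big\|\ge K_m-2^{1-m}.$$
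The $w_k$ are disjoint blocks of $(J_ih_i)_{i\in M}$. Letting $m\to\infty$ finishes the proof. ∎

*Completion of the proof of Theorem A.* If $X$ is AUMD, apply Proposition 1.3 to $L_p(X)$. If it is not, the subspaces $J_iH$ of Proposition 1.5 have no unconditional transversal. The last assertion is Proposition 1.3 with $F_n=X$. ∎

*Remark.* We have $\beta_1(\mathbb C)<\infty$ over the complex field and $\beta_1(\mathbb R)=\infty$ over the real field. So every sequence of infinite dimensional subspaces of complex $L_1$ has an unconditional transversal, while real $L_1$ contains a sequence of copies of $\ell_2$ with none.

## §2. The proof of Theorem B

A *search tree* is a finite rooted binary tree in which each vertex other than a leaf has a left and a right successor and carries a label $ce_i$, with $c>0$ and $i\in\mathbb N$. The index $i$ must exceed all indices in the left subtree of the vertex, and must be smaller than all indices in its right subtree. The trivial tree consists of one leaf.

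Walk from the root to a leaf by tossing a fair coin. Let $L\in c_{00}$ be the sum of the labels at which the walk turns left, and $R\in c_{00}$ the sum of those at which it turns right.

The next lemma is a form of the analytic Stein inequality. Outer functions are used in a similar way in [Q, §4].

**Lemma 2.1.** *Let $N$ be a norm on complex $c_{00}$ with $N(a)=N(|a|)$, whose completion has $\beta_1<K$. Then for every search tree,*
$$\mathbb E N(R)\le4K^2\,\mathbb E N(L)\quad\text{and}\quad\mathbb E N(L)\le4K^2\,\mathbb E N(R).$$

*Proof.* Let $F\in H^\infty$ be the outer function with $F(0)=1$ whose modulus is $2K$ on the upper half of $\mathbb T$ and $1/(2K)$ on the lower half. Let $U$ be given by Lemma 1.1 with $p=1$. By b) and c) of that lemma, $\lambda\mapsto U(x,y+\lambda w)$ is continuous and superharmonic on $\mathbb C$. Composing with $F-1$ and passing to boundary values, we get
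$$\int_{\mathbb T}U\big(x,y+(F(z)-1)w\big)\,dz\le U(x,y).\tag{2.1}$$

Take independent uniform variables $\zeta_1,z_1,\zeta_2,z_2,\dots$ on $\mathbb T$. Let the walk turn left at step $k$ when $z_k$ lies in the upper half. Let $w_k=w_k(z_1,\dots,z_{k-1})$ be the $k$-th label visited, or $0$ if the walk has ended. Put
$$f=\sum\zeta_kw_k,\qquad g=\sum\zeta_k(F(z_k)-1)w_k .$$

Integrate out the variables in reverse order, using (2.1) and Lemma 1.1 c). This gives $\mathbb EU(f,g)\le0$. Hence $\mathbb EN(f-g)\le K\,\mathbb EN(f+g)$, and so $\mathbb EN(f)\le K\,\mathbb EN(f+g)$. The $w_k$ have disjoint supports, so
$$\mathbb EN(R)\le\mathbb EN(f)\le K\,\mathbb EN(f+g)\le2K^2\,\mathbb EN(L)+\tfrac12\,\mathbb EN(R).$$
This is the first inequality. Interchanging left and right gives the second. ∎

**Lemma 2.2.** *Let $N_1,N_2$ be norms as in Lemma 2.1, with $N_1(e_i)=N_2(e_i)=1$ for all $i$. Suppose that $N_1(a)\le2N_2(a)$ whenever $|{\rm supp}\,a|\le\min{\rm supp}\,a$. Put $A=32K^4$. Then every infinite $M_0\subseteq\mathbb N$ has an infinite subset $M$ such that $N_1\le(A+2)N_2$ on vectors supported in $M$.*

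*Proof.* Put $\Gamma=N_1-AN_2$. Let $\Delta$ be the set of $a\in c_{00}$ supported in $M_0$ with $a_i\in2^{-i}\mathbb Z\cap[0,1]$ for all $i$. An *extension of $a$ at $i$* is a vector $a+ce_i\in\Delta$ with $c>0$ and $i$ beyond the support of $a$.

Let $\mathcal B$ be the smallest subset of $\Delta$ obeying two rules:

1) it contains every $a\in\Delta$ with $\Gamma(a)\ge1$;

2) it contains $a$ whenever it contains extensions of $a$ at infinitely many $i$.

*Claim.* Let $a\in\mathcal B$, $n\ge0$ and $\varepsilon>0$. There is a search tree, with all indices greater than $n$, such that $\mathbb E\,\Gamma(a+R)>1-\varepsilon$ and
$$|{\rm supp}\,L|+n\le\min{\rm supp}\,L\quad\text{whenever }L\ne0.\tag{2.2}$$

It suffices to check that the vectors satisfying this conclusion for all $n$ and $\varepsilon$ obey the two rules. For 1), use the trivial tree. For 2), choose $d$ so large that
$$(1-2^{-d})(1-\varepsilon/2)-2^{-d}|\Gamma(a)|>1-\varepsilon .$$

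Let $\mathcal T_0$ be trivial. Given $\mathcal T_{j-1}$, choose an extension $a+c_je_{i_j}$ satisfying the conclusion, with $i_j$ larger than $n+d$ and than every index in $\mathcal T_{j-1}$. Let $\mathcal T'_j$ be a tree for this extension, with parameters $i_j$ and $\varepsilon/2$. Let $\mathcal T_j$ have root label $c_je_{i_j}$, left subtree $\mathcal T_{j-1}$ and right subtree $\mathcal T_j'$.

Consider the walk on $\mathcal T_d$. With probability $2^{-d}$ it always turns left, and then $R=0$. Otherwise its first right turn takes it into some $\mathcal T_j'$. Our choice of $d$ therefore gives $\mathbb E\,\Gamma(a+R)>1-\varepsilon$.

To check (2.2), write $L=L'+L''$, where $L'$ is the part collected inside $\mathcal T'_j$, and $L'=0$ if the walk never turns right. The vector $L''$ has at most $d$ terms. Their indices exceed $n+d$ and lie beyond the support of $L'$. So (2.2) is clear if $L'=0$. Otherwise
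$$\min{\rm supp}\,L=\min{\rm supp}\,L'\ge|{\rm supp}\,L'|+i_j\ge|{\rm supp}\,L|+n .$$
This proves the claim.

Suppose that $0\in\mathcal B$. The claim gives a tree with $\mathbb E\,\Gamma(R)>0$ for which $N_1(L)\le2N_2(L)$ always holds. But Lemma 2.1 gives
$$\mathbb EN_1(R)\le4K^2\,\mathbb EN_1(L)\le8K^2\,\mathbb EN_2(L)\le A\,\mathbb EN_2(R),$$
a contradiction. Thus $0\notin\mathcal B$.

A vector of $\Delta\setminus\mathcal B$ has extensions in $\mathcal B$ at only finitely many $i$, and a finite set supports only finitely many members of $\Delta$. We can therefore choose $M=\{m_1<m_2<\cdots\}\subseteq M_0$ inductively so that no member of $\mathcal B$ is supported in $M$.

Let $a\ge0$ be finitely supported in $M$, with $\max a_i=1$. Round it down to $a'\in\Delta$. Since $N_2(a)\ge1$,
$$N_1(a)\le N_1(a')+1\le AN_2(a')+2\le(A+2)N_2(a).\qquad∎$$

*Proof of Theorem B.* Let $(y_i)$ be normalized and unconditional. Renorm its span so that $\|\sum a_iy_i\|$ depends only on $|a|$. After passing to a subsequence, $(y_i)$ has a spreading model $(\tilde y_i)$, and the norms $\|\sum a_iy_i\|$ and $\|\sum a_i\tilde y_i\|$ agree to within a factor 2 whenever $|{\rm supp}\,a|\le\min{\rm supp}\,a$ (see [BL]).

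The spreading model is finitely representable in $[y_i]$, so it is AUMD. Apply Lemma 2.2 to these two norms, once in each order. We obtain a subsequence of $(y_i)$ equivalent to the subsymmetric sequence $(\tilde y_i)$. ∎

## §3. The proof of Theorem C

In this section and the next the scalars are real. Let $1<p<\infty$. For $u\in L_p(X)$ and $u'\in L_{p'}(X^*)$ we write $u'(u)=\mathbb E\langle u,u'\rangle$.

In (1.6) the different nodes were separated by means of the inequality $p<2$. In a quotient we may instead lift each block on its own, provided that the liftings are consistent with a common family of functionals. The following lemma supplies the small corrections that this requires.

**Lemma 3.1.** *Suppose that $X$ is not isomorphic to a Hilbert space, and let $\eta_s>0$ for $s\ge0$. There are integers $1=n_0<n_1<\cdots$ and positive numbers $\alpha_s,\alpha'_s$, with $\alpha_s\alpha'_s=1/n_s$ and $\alpha_0=\alpha_0'=1$, for which the following holds. For the sets $I\subseteq\mathbb N$ with $|I|=n_s$ there are $u_{s,I}\in L_p(X)$ and $u'_{s,I}\in L_{p'}(X^*)$, of norm at most $\eta_s$, such that*
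$$u'_{t,J}(u_{s,I})=\begin{cases}\alpha_s\alpha'_t\,|I\cap J|&\text{if }s\ne t,\\0&\text{if }s=t.\end{cases}\tag{3.1}$$
*The sequences $(u_{0,\{i\}})_i$ and $(u'_{0,\{i\}})_i$ are weakly null.*

*Proof.* By Kwapień's theorem [K], one of $X$ and $X^*$ fails to have type 2. Call it $V$, and call the other space $W$. The statement is symmetric in the two families, so we may construct $u$ with values in $V$ and $u'$ with values in $W$. Fix unit vectors $e\in V$ and $e'\in W$ with $\langle e,e'\rangle=1$.

Given $\lambda>0$, there are finitely many nonzero $x_j\in V$ with $\sum\|x_j\|^2=1$ and $\mathbb E\|\sum\gamma_jx_j\|>\lambda$, the $\gamma_j$ being independent standard Gaussians. Let $\xi_1,\xi_2,\dots$ be independent copies of the variable which selects $j$ with probability $\|x_j\|^2$ and then takes the value $\pm x_j/\|x_j\|$ with a fair sign. By the finite dimensional central limit theorem, $\mathbb E\|\xi_1+\dots+\xi_n\|\ge\lambda\sqrt n$ for all large $n$.

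Fix such an $n$, and for $|J|=n$ put $Z_J=\sum_{j\in J}\xi_j$. On the finite common range of the $Z_J$, choose a function $\rho$ into the unit ball of $W$ with $\langle z,\rho(z)\rangle\ge\|z\|/2$. Let
$$g_J=\frac{n\,\rho(Z_J)}{\mathbb E\langle Z_J,\rho(Z_J)\rangle}.$$
Using exchangeability for $i\in J$ and independence for $i\notin J$, we have
$$\mathbb E\langle\xi_i,g_J\rangle=\mathbf 1_J(i),\qquad\|g_J\|_\infty\le2\sqrt n/\lambda.\tag{3.2}$$

Let $C$ be an upper Khintchine constant for both $L_p$ and $L_{p'}$, and put $\tau_0=1$. For $t=1,2,\dots$ make three choices, in this order:

1) Take $\sigma_t>0$ with $\sigma_t\sqrt{n_s}\,(\tau_s+\tau_s^{-1})\le2^{-t-1}\eta_s$ for all $s<t$.

2) Put $\tau_t=\eta_t\sigma_t/(2C)$.

3) Take $n_t>n_{t-1}$ and variables $\xi_i^t,g_J^t$ as in (3.2), with $\|g^t_J\|_\infty\le\eta_t\sigma_t\tau_t\sqrt{n_t}/2$.

Let $r_i^t$ be Rademacher variables. All the $\xi_i^t$ and $r_i^t$ are taken independent. Put $\alpha_s=\tau_sn_s^{-1/2}$ and $\alpha_s'=\tau_s^{-1}n_s^{-1/2}$, and define
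$$u_{s,I}=\alpha_s\sum_{i\in I}\Big(\sigma_s^{-1}r_i^s\,e+\sum_{t>s}\sigma_t\,\xi_i^t\Big),\qquad u'_{t,J}=\alpha'_t\Big(\sigma_t^{-1}g_J^t+\sum_{s>t}\sigma_s\sum_{j\in J}r_j^s\,e'\Big).$$
Terms involving $\sigma_0$ are omitted.

By Khintchine's inequality and 2), the first part of $u_{s,I}$ has norm at most $\eta_s/2$. By 1), so does the second. Likewise 3) and 1) bound the two parts of $u'_{t,J}$ by $\eta_t/2$.

In the pairing, only the variables $r^s_i$ contribute when $s>t$. Only $\xi^t_i$ and $g^t_J$ contribute when $s<t$, and nothing contributes when $s=t$. This gives (3.1).

For fixed $t$, the sequences $(\xi_i^t)_i$ and $(r_i^te')_i$ are uniformly bounded, independent and of mean zero, with values in finite dimensional spaces. So they are weakly null. Since $\sum\sigma_t<\infty$, the last assertion follows. ∎

**Proposition 3.2.** *If $L_p(X)$ is not isomorphic to a Hilbert space, then some quotient of $L_p(X)$ contains a normalized weakly null sequence $(y_i)$ with ${\rm unc}(y_i)_{i\in M}\ge\beta_p(X)$ for every infinite $M$.*

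*Proof.* Since $L_p(L_p(X))$ is isometric to $L_p(X)$, we may replace $X$ by $L_p(X)$. So assume that $X$ is not isomorphic to a Hilbert space.

We use the coding of §1 with $H=\mathbb R$ and $\mathcal D=\{1\}$, so that a block is simply a finite set. Take the integers $n_s$ from Lemma 3.1, applied with $\eta_s=\delta_s/B_s^2$. Let the variables of that lemma be independent of all the $\theta_i^s$.

Define $\Psi_s$ from $\psi^m_k$ as $\Phi_s$ was defined from $\varphi_k^m$, and let $\Psi_0$ be a norming functional for $x_0$. Put $c_s=\mathbb E\langle\Phi_s,\Psi_s\rangle$. Then $c_0=1$ and $|c_s|\le B_s^2$. We have
$$\mathbb E\big\langle\Phi_sS(s,I),\Psi_tS(t,J)\big\rangle=\begin{cases}c_s|I\cap J|/n_s&\text{if }s=t,\\0&\text{if }s\neq t.\end{cases}\tag{3.3}$$
Indeed, $\Phi_s$ and $\Psi_s$ depend only on the variables attached to the predecessors of $s$. This gives the first case. If $s\ne t$, then one of the two, say $t$, is not a predecessor of the other. Then $S(t,J)$ has mean zero and is independent of the other three factors.

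For $|I|=n_s$ put
$$x_{s,I}=\Phi_sS(s,I)+u_{s,I},\qquad f_{s,I}=\Psi_sS(s,I)+c_su'_{s,I}.$$
When these are paired, the mixed terms vanish by independence, because $\Phi_sS(s,I)$ and $\Psi_tS(t,J)$ have mean zero. So (3.1) and (3.3) give, for all $s$ and $t$,
$$f_{t,J}(x_{s,I})=\alpha_s\alpha_t'c_t\,|I\cap J|.\tag{3.4}$$

Let $Q$ be the quotient map of $L_p(X)$ whose kernel is $\bigcap_{t,J}\ker f_{t,J}$, and let $y_i=Qx_{0,\{i\}}$. This sequence is weakly null. It is bounded away from zero, since the functionals $f_{0,\{i\}}$ are uniformly bounded and $f_{0,\{i\}}(x_{0,\{i\}})=1$.

By (3.4), every $f_{t,J}$ vanishes on $x_{s,I}-\alpha_s\sum_{i\in I}x_{0,\{i\}}$. Therefore
$$Qx_{s,I}=\alpha_s\sum_{i\in I}y_i .$$

Given $M$ and $m$, choose an $m$-special sequence of sets $I_k\subseteq M$. The vectors $w_k=Qx_{s_k,I_k}$ are disjoint blocks of $(y_i)_{i\in M}$, and $\|\sum w_k\|\le1+2^{-m}$ by (1.3).

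The functional $f=\sum_kf_{s_k,I_k}$ passes to the quotient, and $\|f\|\le1+2^{-m}$ by (1.4). By (3.4) and (1.4),
$$f\Big(\sum\varepsilon_k^mw_k\Big)=\sum\varepsilon^m_kc_{s_k}>K_m .$$
Hence ${\rm unc}(y_i)_{i\in M}\ge K_m(1+2^{-m})^{-2}$. Let $m\to\infty$ and normalize the $y_i$. ∎

*Proof of Theorem C.* Suppose that $X$ is not UMD. Then $L_p(X)$ is not isomorphic to a Hilbert space, and Proposition 3.2 gives a quotient failing (WU). If $p<2$, Proposition 1.5 shows that $L_p(X)$ itself fails (WU).

Conversely, let $X$ be UMD and let $Y$ be a quotient of $L_p(X)$. The UMD constant does not increase under quotients [HNVW], so $\beta_p(Y)\le\beta_p(X)$. Let $K>\beta_p(X)$, and let $U$ be given by Lemma 1.1 for $Y$.

Over the reals, b) and c) imply that $U$ is continuous and concave in each variable. It is thus weakly upper semicontinuous in each variable. If $(x_i)$ is normalized and weakly null in $Y$, then
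$$\limsup_i\max\{U(x+ax_i,y),\,U(x,y+ax_i)\}\le U(x,y)$$
for all $x,y,a$. By b) and the compactness of $C_n\times[-1,1]$, we can choose a subsequence satisfying (1.1) inductively. Lemma 1.2 shows that it is unconditional. ∎

The proof gives uniform-(WU) with any constant greater than $\beta_p(X)$. By Proposition 3.2 this bound is exact unless $L_p(X)$ is isomorphic to a Hilbert space.

## §4. The proof of Theorem D

**Lemma 4.1.** *Let $Z=(\sum Z_k)_{\ell_2}$, where each $Z_k$ is isomorphic to a Hilbert space. Every normalized weakly null sequence in $Z$ has a subsequence with a lower $\ell_2$ estimate.*

*Proof.* If for some $k$ the $k$-th coordinates do not tend to zero in norm, a subsequence of them is equivalent to the basis of $\ell_2$. Otherwise a subsequence is a small perturbation of vectors supported on disjoint sets of summands. ∎

*Proof of Theorem D.* Let $\Lambda=\{4^{j^2}:j\ge1\}$, and put $\omega(m,n)=\min\{\sqrt{m/n},\sqrt{n/m}\}$. Then
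$$\sum_{\substack{n,n'\in\Lambda\\ n\ne n'}}\omega(n,n')\le1,\qquad\sum_{n\in\Lambda}\omega(m,n)\le3\quad(m\ge1).\tag{4.1}$$

Let $\sigma$ be an injection into $\Lambda$ from the set of finite sequences, possibly empty, of finite subsets of $\mathbb N$. Write $w(E)=|E|^{-1/2}\mathbf 1_E$. Fix $k$. A *special vector* is a vector
$$v=\sum_{j=1}^kw(E_j),\qquad E_1<\dots<E_k,\quad|E_j|=\sigma(E_1,\dots,E_{j-1}).$$
The cardinalities $|E_j|$ in a special vector are distinct.

For an interval $J$, let $Jg$ be the restriction of $g$ to $J$. Define on $\ell_2$
$$N(g)=\max\Big\{\|g\|_2,\ \sup_{v\text{ special}}|\langle g,v\rangle|\Big\},\qquad\|g\|_*=\sup\Big(\sum_lN(J_lg)^2\Big)^{1/2}.$$
The last supremum is over finite families of disjoint intervals. Then $\|g\|_2\le\|g\|_*\le\sqrt k\,\|g\|_2$.

Let $Z_k$ be $\ell_2$ with the norm dual to $\|\cdot\|_*$. Its unit vector basis is normalized and weakly null, and special vectors have norm at most 1. For disjoint intervals we have $\sum\|J_lg\|_*^2\le\|g\|_*^2$. By duality,
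$$\Big\|\sum x_l\Big\|^2\le\sum\|x_l\|^2\quad\text{for successive blocks }x_l\text{ in }Z_k.\tag{4.2}$$

*Claim.* If $\sum w(E_j)$ is special and $g=\sum(-1)^jw(E_j)$, then $\|g\|_*\le9\sqrt k$.

It suffices to show that $|\langle Jg,v'\rangle|\le9\|Jg\|_2$ for every interval $J$ and every special vector $v'=\sum w(E_j')$.

At most two of the $E_j$ meet $J$ without being contained in it. For such a set, with $m=|E_j\cap J|$, (4.1) gives
$$\langle Jw(E_j),v'\rangle\le\sum_{n\in\Lambda}\frac{\min(m,n)}{\sqrt{|E_j|\,n}}\le3\sqrt{m/|E_j|}\le3\|Jg\|_2 .$$

The indices $j$ with $E_j\subseteq J$ form an interval. If there are any, then $\|Jg\|_2\ge1$. Consider the terms $(-1)^j\langle w(E_j),w(E'_{j'})\rangle$ for these $j$. Those with $|E_j|\ne|E'_{j'}|$ contribute at most 1 in absolute value, by (4.1).

Equal cardinalities force $j=j'$ and $E_i=E'_i$ for all $i<j$. So the remaining terms consist of an alternating sum of consecutive ones and at most one further term, of modulus at most 1. They contribute at most 2. The total is at most $(6+1+2)\|Jg\|_2$, which proves the claim.

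It follows that $\|g\|_{Z_k}\ge\langle g,g\rangle/\|g\|_*\ge\sqrt k/9$. Every infinite set supports a special vector. Hence every subsequence of the basis of $Z_k$ has unconditional constant at least $\sqrt k/9$.

The reflexive space $Z=(\sum Z_k)_{\ell_2}$ therefore fails uniform-(WU). On the other hand, a normalized weakly null sequence in $Z$ has a subsequence which is a summable perturbation of finitely supported vectors whose components in each $Z_k$ are successive. By (4.2) this subsequence has an upper $\ell_2$ estimate. Lemma 4.1 supplies the lower estimate. ∎

Problem 1 of [O] asks whether (WU) passes to quotients of spaces not containing $\ell_1$. Theorem C shows that it need not, even for uniformly convex lattices.

**Corollary 4.2.** *There is a uniformly convex Banach lattice with (WU) which has a quotient failing (WU).*

*Proof.* Let $X_0=\mathbb R$ and $X_{k+1}=\ell_2^2(\ell_4^2(X_k))$. Qiu [Q] proved that $\beta_2(X_k)\to\infty$. So $X=(\sum X_k)_{\ell_2}$ is not UMD, and $Z=L_2(X)$ has a quotient failing (WU).

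The lattice $Z$ is 2-convex and 4-concave with constants one. It is therefore uniformly convex, with modulus of smoothness of power type 2 [LT, Theorem 1.f.1]. Thus for some $C$,
$$\|x+y\|^2+\|x-y\|^2\le2\|x\|^2+C\|y\|^2\qquad(x,y\in Z).$$

By Mazur's argument, a normalized weakly null sequence has a subsequence $(x_n)$ with $\|x\|\le(1+2^{-n})\|x-ax_n\|$ for all $x\in[x_i]_{i<n}$ and all $a$. Then
$$\|x+ax_n\|^2\le(1+2^{1-n})\|x\|^2+Ca^2 ,$$
which yields an upper $\ell_2$ estimate. Since $Z=(\sum L_2(X_k))_{\ell_2}$, Lemma 4.1 gives a further subsequence equivalent to the basis of $\ell_2$. ∎

## §5. Open problems

The space $L_1$ also satisfies the one-sided inequality $\|\sum d_k\|_p\le C\,\mathbb E_\varepsilon\|\sum\varepsilon_kd_k\|_p$ for all martingale difference sequences, with independent random signs $\varepsilon_k$. This property is known as ${\rm UMD}^-$. Our use of Burkholder's function requires control of every choice of signs.

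**Problem 1.** Does every infinite dimensional ${\rm UMD}^-$ space contain an unconditional basic sequence?

The search trees of §2 compare a sequence with its spreading model, but they do not produce arbitrary permutations.

**Problem 2.** Does every infinite dimensional AUMD space contain a symmetric basic sequence?

The sequences constructed in Proposition 3.2 have no unconditional subsequence, but their spans may well contain unconditional sequences.

**Problem 3.** Let $X$ fail UMD and let $1<p<\infty$, $p\ne2$. Must some quotient of $L_p(X)$ have an infinite dimensional subspace with no unconditional basic sequence?

## References

[A] D. J. Aldous, *Unconditional bases and martingales in $L_p(F)$*, Math. Proc. Cambridge Philos. Soc. **85** (1979), 117–123.

[BL] B. Beauzamy and J.-T. Lapresté, *Modèles étalés des espaces de Banach*, Hermann, Paris, 1984.

[B] D. L. Burkholder, *Martingales and Fourier analysis in Banach spaces*, Lecture Notes in Math. **1206**, Springer, 1986, 61–108.

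[F] V. Ferenczi, *A uniformly convex hereditarily indecomposable Banach space*, Israel J. Math. **102** (1997), 199–225.

[G] D. J. H. Garling, *On martingales with values in a complex Banach space*, Math. Proc. Cambridge Philos. Soc. **104** (1988), 399–406.

[GM] W. T. Gowers and B. Maurey, *The unconditional basic sequence problem*, J. Amer. Math. Soc. **6** (1993), 851–874.

[HNVW] T. Hytönen, J. van Neerven, M. Veraar and L. Weis, *Analysis in Banach Spaces I*, Springer, 2016.

[JMS] W. B. Johnson, B. Maurey and G. Schechtman, *Weakly null sequences in $L_1$*, J. Amer. Math. Soc. **20** (2007), 25–36.

[JZ] W. B. Johnson and B. Zheng, *Subspaces and quotients of Banach spaces with shrinking unconditional bases*, Israel J. Math. **185** (2011), 375–388.

[K] S. Kwapień, *Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients*, Studia Math. **44** (1972), 583–595.

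[LT] J. Lindenstrauss and L. Tzafriri, *Classical Banach Spaces I, II*, Springer, 1977, 1979. (Theorem 1.f.1 refers to volume II.)

[MR] B. Maurey and H. P. Rosenthal, *Normalized weakly null sequence with no unconditional subsequence*, Studia Math. **61** (1977), 77–98.

[MS] V. D. Milman and G. Schechtman, *Asymptotic Theory of Finite Dimensional Normed Spaces*, Lecture Notes in Math. **1200**, Springer, 1986.

[O] E. Odell, *On quotients of Banach spaces having shrinking unconditional bases*, Illinois J. Math. **36** (1992), 681–695.

[ORS] E. Odell, H. P. Rosenthal and Th. Schlumprecht, *On weakly null FDD's in Banach spaces*, Israel J. Math. **84** (1993), 333–351.

[Pe] A. M. Pełczar, *Subsymmetric sequences and minimal spaces*, Proc. Amer. Math. Soc. **131** (2003), 765–771.

[Pi] M. Piasecki, *A geometrical characterization of AUMD Banach spaces via subharmonic functions*, Demonstratio Math. **30** (1997), 641–654.

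[Q] Y. Qiu, *On the UMD constants for a class of iterated $L_p(L_q)$ spaces*, J. Funct. Anal. **263** (2012), 2409–2429.

[R] H. P. Rosenthal, *On subspaces of $L^p$*, Ann. of Math. **97** (1973), 344–373.
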